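\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Cond}[Thm]{Condition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\bfA}{\mathbf{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfd}{\mathfrak{d}}
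\newcommand{\Kb}{\overline{K}}

\title[Smooth Fano varieties over global function fields]{Smooth Fano varieties over global function fields: undecidability and failure of the Brauer--Manin principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G12; Secondary 11U05, 14G17, 14J45.}

\begin{document}

\begin{abstract}
Over every global function field, we prove that the existence of a rational point on a smooth Fano variety is undecidable, and that the \'etale Brauer--Manin obstruction is not the only obstruction to the Hasse principle for smooth Fano varieties.
Both results are obtained by embedding an arbitrary projective scheme in a smooth Fano variety with the same rational points.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Kebekus, Pereira and Smeets \cite{KPS} constructed simply connected fourfolds over global function fields whose lack of rational points is not explained by the Brauer--Manin obstruction.
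The earlier examples of Skorobogatov \cite{Sko} and Poonen \cite{PoIns} have large fundamental groups, and those of \cite{KPS} rest on a Mordell type theorem for orbifold curves.
In this article we show that the same failure occurs for Fano varieties, and that no algorithm can detect their rational points.

By a {\it smooth Fano variety} we mean a smooth, projective, geometrically integral variety with ample anticanonical bundle.
Over a number field such a variety is rationally connected, and a conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that the Brauer--Manin obstruction is the only obstruction to the existence of a rational point.
One may ask the same for Fano varieties over a global function field, that is, over a finite extension of $\mbF_p (t)$.
There are positive results: Tian \cite{Tian} proved the Hasse principle for smooth cubic hypersurfaces of dimension at least $4$ when $p \ge 7$, and for smooth intersections of two quadrics of dimension at least $3$ when $p$ is odd.
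Phenomena special to characteristic $p$ have been found recently.
Bernasconi and Valloni \cite{BV} derived Brauer--Manin obstructions from the failure of Kodaira vanishing, and Valloni \cite{Val} gave a supersingular K3 surface in characteristic $2$ whose rational points are not dense in its Brauer--Manin set.

Hilbert's tenth problem has a negative answer over every global function field, by the work of Pheidas \cite{Phe}, Videla \cite{Vid}, Shlapentokh \cite{Shl} and Eisentr\"ager \cite{Eis}.
This is a statement about arbitrary affine varieties.
Over number fields, Poonen \cite{PoEx} reduced the problem for arbitrary varieties to the problem for smooth projective ones, using resolution of singularities.
Over global function fields we know of no earlier undecidability result for smooth projective varieties, Fano or not.

For a projective variety $X$ over a global function field $K$, we write $X (\bfA_K)$ for the set of adelic points, and $X (\bfA_K)^{\Br}$, $X (\bfA_K)^{\text{\'et},\Br}$ for the Brauer--Manin set and the \'etale Brauer--Manin set.
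Our results are as follows.

\begin{Thm} \label{mainthm1}
Let $K$ be a global function field.
There is no algorithm which, given equations of a smooth Fano variety $X$ over $K$, decides whether $X (K)$ is empty.
This remains true if the input is restricted to geometrically simply connected $X$ of geometric Picard number one with $X (\bfA_K)^{\Br} \ne \emptyset$.
\end{Thm}

\begin{Thm} \label{mainthm2}
For every prime $p$ there is an integer $n_p$ with the following property.
Over every global function field $K$ of characteristic $p$ and for every $n \ge n_p$, there is a smooth Fano variety $X$ of dimension $n$ such that
\[
X (K) = \emptyset \quad \text{and} \quad X (\bfA_K)^{\textup{\'et},\Br} = X (\bfA_K)^{\Br} \ne \emptyset.
\]
Moreover $X$ is geometrically simply connected, has geometric Picard number one, and has a $0$-cycle of degree one.
\end{Thm}

Both theorems come from the following one.

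\begin{Thm} \label{mainthm3}
Let $K$ be a global function field and $Z$ a projective $K$-scheme.
For every sufficiently large $n$, there are a smooth Fano variety $X$ of dimension $n$ over $K$ and a closed immersion $Z \subset X$ with the following properties.
\begin{enumerate}
\item $X (K) = Z (K)$.
\item For every $\alpha \in \Br (X)$ there is $\alpha_0 \in \Br (K)$ such that $\alpha (z) = (\alpha_0)_L$ for every field $L \supset K$ and every $z \in Z (L)$.
\item $X$ is geometrically simply connected and has geometric Picard number one.
\end{enumerate}
Equations of such an $X$ can be computed from equations of $Z$.
\end{Thm}

Our varieties are not separably rationally connected (Proposition \ref{prop:forms}).
Thus we do not settle Colliot-Th\'el\`ene's conjecture over number fields, nor its analogue for separably rationally connected varieties over function fields.
We also say nothing about the existence of rational points when the constant field is algebraically closed.

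The variety $X$ is a purely inseparable quotient of a singular Fano complete intersection $X'$ containing $Z$.
Over one completion of $K$, all points of $X'$ lie on $Z$, where $X'$ is very singular.
The quotient removes the singularities, and differential forms prevent it from acquiring new rational points.
The idea that inseparable maps produce differential forms on Fano varieties is due to Koll\'ar \cite{KolNon}.
Waldron and Witaszek \cite{WW} used quotients by regular foliations to construct an irregular smooth Fano fourfold in characteristic $2$, and the first of our vector fields is the one used by Hirokado \cite{Hir}.
Our height bound follows the method of Samuel \cite{Sam}.
The use of a finite counterexample to the Hasse principle inside a singular variety with no non-constant Brauer classes is taken from Harpaz and Skorobogatov \cite{HS}.

The article is organized as follows.
Section \ref{sec:prelim} collects results on singular complete intersections and a form of Bertini's theorem.
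In Section \ref{sec:quot} we study an inseparable quotient of projective space and its rational points.
Theorems \ref{mainthm3}, \ref{mainthm2} and \ref{mainthm1} are proved in Sections \ref{sec:pf3}, \ref{sec:pf2} and \ref{sec:pf1}, in this order.
In Section \ref{sec:supple} we exhibit global differential forms on our varieties.

\section{Preliminaries} \label{sec:prelim}

\subsection{Singular complete intersections}

In this subsection $K$ is any field.
No smoothness or reducedness is assumed of a complete intersection.

\begin{Thm}[{\cite[Exp.~XII, Corollaires 3.5 and 3.7]{SGA2}}] \label{thm:Lef}
A complete intersection of dimension at least $3$ in $\mbP^N_{\Kb}$ is connected and simply connected, and its Picard group is generated by $\mcO (1)$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 1.1.3]{CS}}] \label{thm:purity}
Let $(O, \mfm)$ be a Noetherian local complete intersection ring of dimension at least $4$.
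Then the restriction $\Br (O) \to \Br (\Spec O \setminus \{\mfm\})$ is an isomorphism.
\end{Thm}

\begin{Lem} \label{lem:Brconst}
Let $X' \subset \mbP^N_K$ be a complete intersection of dimension at least $3$ and let $\alpha \in \Br (X')$.
Then there is $\alpha_0 \in \Br (K)$ such that $\alpha (z) = (\alpha_0)_L$ for every field $L \supset K$ and every $z \in X' (L)$.
\end{Lem}

\begin{proof}
Let $O$ be the local ring at the vertex of the affine cone over $X'$.
Its punctured spectrum maps to $X'$, and the pullback of $\alpha$ extends to a class $\tilde{\alpha} \in \Br (O)$ by Theorem \ref{thm:purity}.
Let $\alpha_0 \in \Br (K)$ be the value of $\tilde{\alpha}$ at the vertex.

Given $z = (z_0 : \cdots : z_N) \in X' (L)$, consider the local homomorphism $O \to L [s]_{(s)}$ with $x_i \mapsto s z_i$.
The image of $\tilde{\alpha}$ agrees with the constant class $\alpha (z)$ over $L (s)$.
The map $\Br (L [s]_{(s)}) \to \Br (L (s))$ is injective, so they agree over $L [s]_{(s)}$.
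Setting $s = 0$ gives the assertion.
\end{proof}

\subsection{Smoothness of general zero loci}

Let $T$ be a smooth variety over $K$, $\mcM$ an invertible sheaf on $T$, and $W$ a finite dimensional space of sections of $\mcM$.
We say that $W$ {\it generates $1$-jets} if $W \otimes \Kb \to \mcM \otimes (\mcO_{T_{\Kb},y}/\mfm_y^2)$ is surjective for every $y \in T (\Kb)$.

\begin{Lem} \label{lem:Bertini}
Suppose that $W$ generates $1$-jets.
Let $f$ be a section of $\mcM$ and $1 \le c \le \dim T$.
Then $c$ general members of $f + W$ define a smooth subscheme of pure codimension $c$ in $T$.
\end{Lem}

\begin{proof}
The tuples which vanish at a given point with linearly dependent differentials have codimension $c + (\dim T - c + 1)$ in $(f + W)^c$.
This exceeds $\dim T$.
\end{proof}

\section{Inseparable quotients of projective space} \label{sec:quot}

From now on $K$ is a global function field of characteristic $p$ and genus $g$.
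We fix a place $v$ of $K$ and an element $t \in K$ with $v (t) = 1$.
Let $r \ge 2$ and $N \ge r (r+3)$ be integers, and set $S = K [x_0,\dots,x_N]$ and $\mbP^N = \Proj S$.
For a column vector $x = (x_i)$ we write $x^{[j]} = (x_i^{p^j})$.
Consider the $K$-linear derivations
\[
D_j = \sum_{i=0}^N x_i^{p^j} \frac{\partial}{\partial x_i}, \qquad j = 1,\dots,r,
\]
and let $R \subset S$ be their common kernel.
It is a graded subalgebra containing $K [x_0^p,\dots,x_N^p]$.
Hence $R$ is finitely generated, and
\[
\pi \colon \mbP^N \to Y := \Proj R
\]
is a finite universal homeomorphism.
We also write $\pi$ for the map $\Spec S \to \Spec R$.
We set
\[
\rho = 1 + p + \cdots + p^r, \qquad \kappa = (p-1) \sum_{j=1}^r (p^j - 1).
\]

For a subset $I \subset \{0,\dots,N\}$ with $r+1$ elements, let $\Delta_I$ be the minor of the matrix $(x, x^{[1]}, \dots, x^{[r]})$ formed by the rows in $I$.
A derivation acts only on the first column, so $\Delta_I \in R_{\rho}$.
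Let $\Sigma \subset \mbP^N$ be the common zero set of the $\Delta_I$.
By Moore's determinant formula, a geometric point lies on $\Sigma$ if and only if its coordinates span an $\mbF_p$-vector space of dimension at most $r$.
So $\Sigma$ is the finite union of the linear subspaces of dimension $r-1$ defined over $\mbF_p$.
We set $U = \mbP^N \setminus \Sigma$ and $Y^{\circ} = \pi (U)$, and we denote by $\hat{Y}^{\circ} \subset \Spec R$ the open set where some $\Delta_I$ is non-zero.

\subsection{Local charts}

\begin{Lem} \label{lem:charts}
\begin{enumerate}
\item $\hat{Y}^{\circ}$ is smooth.
At each geometric point its cotangent space is spanned by the $d (x_i^p)$ and the $d \Delta_I$, and the kernel of $\pi^*$ on this space is of dimension $r$ and is spanned by the $d (x_i^p)$.
\item $\hat{Y}^{\circ} \to Y^{\circ}$ is a Zariski locally trivial $\mbG_m$-torsor.
In particular $Y^{\circ}$ is smooth, and $\mcL = \mcO_Y (1)|_{Y^{\circ}}$ is invertible with $\pi^* \mcL \cong \mcO_U (1)$.
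\item $\pi^* \omega_{Y^{\circ}} \cong \mcO_U (\kappa - N - 1)$.
\end{enumerate}
\end{Lem}

\begin{proof}
For a subset $J \subset \{0,\dots,N\}$ with $r$ elements, let $\mu = \mu_J$ be the corresponding minor of $(x^{[1]},\dots,x^{[r]})$.
The open sets $\mu_J \ne 0$ cover $\hat{Y}^{\circ}$.
Taking linear combinations of the $D_j$ with coefficients in $K [x_0^p,\dots,x_N^p]_{\mu}$, we obtain derivations $E_i$ of $S_{\mu}$, for $i \in J$, with common kernel $R_{\mu}$ and with $E_i (x_l) = \delta_{il}$ for $l \in J$.
Each $E_i (x_l)$, $0 \le l \le N$, is killed by all $K$-linear derivations.
Hence the $E_i$ commute and $E_i^p = 0$.
By Taylor's formula, $S_{\mu}$ is free over $R_{\mu}$ with basis $\prod_{i \in J} x_i^{a_i}$, $0 \le a_i < p$.

Consider the two maps
\[
\begin{split}
\big( (x_i)_{i \in J}, (\Delta_{J \cup \{l\}})_{l \notin J} \big) &\colon \Spec S_{\mu} \to \mbA^{N+1}, \\
\big( (x_i^p)_{i \in J}, (\Delta_{J \cup \{l\}})_{l \notin J} \big) &\colon \Spec R_{\mu} \to \mbA^{N+1}.
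\end{split}
\]
The first is \'etale because $\partial \Delta_{J \cup \{l\}}/\partial x_l = \pm \mu$.
By the preceding paragraph, it is the base change of the second along the faithfully flat map $\mbA^{N+1} \to \mbA^{N+1}$ which raises the first $r$ coordinates to the $p$th power.
So the second map is \'etale, and (1) follows.

Since $p$ divides $\rho - 1$, the element $\Delta_I/x_k^{\rho - 1}$ is a homogeneous unit of degree one in $R [1/(\Delta_I x_k^p)]$.
This proves (2).

The $D_j$ span a subbundle $\mcF \cong \bigoplus_{j=1}^r \mcO_U (1 - p^j)$ of the tangent bundle of $U$, and $\mcF$ annihilates $\mcO_{Y^{\circ}}$.
The map $U \to Y^{\circ}$ has degree $p^r$, so $\mcF$ is the foliation defining it.
The formula $\pi^* \omega_{Y^{\circ}} \cong \omega_U \otimes (\det \mcF)^{1-p}$ for the quotient by a smooth foliation (see \cite{Eke}) gives (3).
\end{proof}

\begin{Lem} \label{lem:jets}
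If $e \ge \rho + 1$, then $R_{pe}$ generates $1$-jets of $\mcL^{pe}$ on $Y^{\circ}$.
\end{Lem}

\begin{proof}
Fix a geometric point of $\hat{Y}^{\circ}$, and choose $k$ and $I_0$ such that $x_k^p$ and $\Delta_{I_0}$ do not vanish there.
The element $x_k^{p (e - \rho)} \Delta_{I_0}^p$ lies in $R_{pe}$, and so do its products with the ratios $x_i^p/x_k^p$ and $\Delta_I/\Delta_{I_0}$.
It therefore suffices to show that the span $E$ of the differentials of these ratios has dimension at least $N$.

The unit $\Delta_{I_0}^p/(x_k^p)^{\rho}$ is a polynomial in the $x_i^p/x_k^p$.
Its logarithmic differential is $- d (x_k^p)/x_k^p$, because $\rho \equiv 1 \pmod p$.
Hence $E$ contains $d (x_k^p)$, and then every $d (x_i^p)$.
By Lemma \ref{lem:charts}.(1), $E$ and $d \Delta_{I_0}$ together span the cotangent space of $\hat{Y}^{\circ}$, which has dimension $N+1$.
\end{proof}

\subsection{A linear subspace transverse to the foliation}

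Choose $r$ disjoint blocks of $r+1$ coordinates.
For $k = 1,\dots,r$, let $\varepsilon_k \in K^{N+1}$ be the vector with entries $1,t,\dots,t^r$ in the $k$th block and zero elsewhere.
By Moore's formula, the vectors $\varepsilon_k^{[j]}$ with $1 \le k \le r$ and $0 \le j \le r$ are linearly independent.
We choose linear forms $\lambda_{j,k}$ over $K$ with $\lambda_{j,k} (\varepsilon_l^{[i]}) = \delta_{ij} \delta_{kl}$.
Let $\Lambda \cong \mbP^{r-1}$ be the linear subspace of $\mbP^N$ spanned by $\varepsilon_1,\dots,\varepsilon_r$.
For $z = \sum_k z_k \varepsilon_k$ we have
\begin{equation} \label{eq:lambda}
z^{[j]} = \sum_k z_k^{p^j} \varepsilon_k^{[j]}, \qquad \lambda_{i,k} (z^{[j]}) = \delta_{ij} z_k^{p^j}.
\end{equation}
We set
\[
W = \{\, G \in R_{p (\rho + 2)} \mid G|_{\Lambda} = 0 \,\}.
\]

\begin{Lem} \label{lem:Lambda}
\begin{enumerate}
\item $\Lambda \subset U$, and $\pi|_{\Lambda} \colon \Lambda \to Y^{\circ}$ is a closed immersion.
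\item $W$ has no base points on $\mbP^N \setminus \Lambda$, and it generates $1$-jets on $Y^{\circ} \setminus \pi (\Lambda)$.
\item At each geometric point of $\Lambda$, the differentials of the members of $W$, taken on $\mbP^N$, span a space of dimension at least $2r$.
\end{enumerate}
\end{Lem}

\begin{proof}
For linear forms $\ell_0,\dots,\ell_r$ we set $\Delta (\ell_0,\dots,\ell_r) = \det (\ell_i (x^{[j]}))$, which is a linear combination of the $\Delta_I$.
By \eqref{eq:lambda}, the element
\[
\Delta_{k,l} = \Delta (\lambda_{0,k}, \lambda_{1,l}, \dots, \lambda_{r,l})
\]
restricts to $z_k z_l^{\rho - 1}$ on $\Lambda$.
Thus $\Lambda \subset U$.
The chart $z_l \ne 0$ of $\Lambda$ is the inverse image of the open set $\Delta_{l,l} \ne 0$, and $\Delta_{k,l}/\Delta_{l,l}$ restricts to $z_k/z_l$.
Since $\Lambda$ is proper, (1) follows.

The space $W$ contains $\ell^p R_{p (\rho+1)}$, and in particular $\ell^{p (\rho+2)}$, for every linear form $\ell$ vanishing on $\Lambda$.
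So (2) follows from Lemma \ref{lem:jets}.

For (3), let $z = \sum z_k \varepsilon_k$ with $z_l \ne 0$, and let $\ell$ be a linear form vanishing on all the $\varepsilon_k^{[j]}$.
The first row of the matrix defining $\Delta (\ell, \lambda_{1,l},\dots,\lambda_{r,l})$ vanishes on $\Lambda$, and all its entries except $\ell (x)$ have zero differential.
Hence
\[
\Delta (\ell, \lambda_{1,l},\dots,\lambda_{r,l}) \, \Delta_{l,l}^{p-1} \lambda_{0,l}^{2p}
\]
belongs to $W$, and its differential at $z$ is a non-zero multiple of $d \ell$.
The forms $\ell$ make up a space of dimension $N + 1 - r (r+1) \ge 2r$.
\end{proof}

\subsection{Rational points that do not lift}

Let $K' = K^{1/p}$.
It is a global function field of genus $g$, and the kernel of $d \colon K' \to \Omega^1_{K'/\mbF_p}$ is $K$.
The height of $x \in \mbP^N (K')$ is
\[
h (x) = - \sum_u \deg (u) \min_i \ord_u (x_i) \ge 0,
\]
where $u$ runs over the places of $K'$.
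A point of height $h$ is given by $N+1$ sections of an invertible sheaf of degree $h$ on the curve with function field $K'$.
The constant field is finite, so the points of bounded height form a finite set, which can be listed by computing Riemann--Roch spaces.

\begin{Lem} \label{lem:height}
Let $G_1,\dots,G_r \in S$ be forms with no common zero on $\Sigma$.
Then there is a number $c$, computable from the $G_b$, with the following property.
If $y \in Y (K)$ and all the $G_b$ vanish at the point $x = \pi^{-1} (y)$, then either $x \in \mbP^N (K)$, or $x \in \mbP^N (K')$ and $h (x) \le c$.
\end{Lem}

\begin{proof}
By the Nullstellensatz, there are an integer $a$ and forms $g_{i,I} \in S$ such that
\begin{equation} \label{eq:null}
x_i^a \equiv \sum_I g_{i,I} \Delta_I \pmod{G_1,\dots,G_r}, \qquad i = 0,\dots,N.
\end{equation}
They can be found by linear algebra, trying $a = 1,2,\dots$ in turn.
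Let $\mfd = \sum_u d_u u$ be an effective divisor of $K'$ bounding the poles of all coefficients of the $g_{i,I}$.
We set $c = 2g - 2 + \deg \mfd$.

The point $y$ lies on $Y^{\circ}$, and it lifts to $\hat{Y}^{\circ} (K)$ by Lemma \ref{lem:charts}.(2).
So $x$ is represented by a vector, again denoted by $x$, such that $x_i^p \in K$ and $\Delta_I (x) \in K$ for all $i$ and $I$.
Its entries lie in $K'$.
Assume that the point $x$ is not in $\mbP^N (K)$, so that $d x \ne 0$.
The equations $d (\Delta_I (x)) = 0$ say that all maximal minors of $(dx, x^{[1]},\dots,x^{[r]})$ vanish.
The vectors $x^{[1]},\dots,x^{[r]}$ are linearly independent, and therefore
\[
d x = \sum_{j=1}^r \eta_j x^{[j]}
\]
with $\eta_j \in \Omega^1_{K'/\mbF_p}$ not all zero.

Let $u$ be a place of $K'$ and $m_u = \min_i \ord_u (x_i)$.
Write $x = f \tilde{x}$ with $f \in K'$ and $\ord_u (f) = m_u$.
Then
\[
d \tilde{x} = - \frac{d f}{f} \, \tilde{x} + \sum_{j=1}^r f^{p^j - 1} \eta_j \, \tilde{x}^{[j]}.
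\]
Both $\tilde{x}$ and $d \tilde{x}$ are regular at $u$.
By Cramer's rule, $\Delta_I (\tilde{x}) f^{p^j - 1} \eta_j$ is regular at $u$ for every $I$ and $j$.
Some $\tilde{x}_i$ is a unit at $u$, so \eqref{eq:null} provides an $I$ with $\ord_u \Delta_I (\tilde{x}) \le d_u$.
It follows that
\[
\ord_u (\eta_j) + (p^j - 1) m_u \ge - d_u.
\]
Choose $j$ with $\eta_j \ne 0$, multiply by $\deg (u)$ and sum over $u$.
We obtain $(p^j - 1) h (x) \le 2g - 2 + \deg \mfd = c$.
\end{proof}

\section{Proof of Theorem \ref{mainthm3}} \label{sec:pf3}

We write $Z$ as the subscheme of $\mbP^{r-1}$, $r \ge 2$, defined by forms $g_1,\dots,g_m$ of a common degree $b \ge 1$.
We use the notation of Section \ref{sec:quot} with this $r$ and with $N = n + r + 1$.
Let $e$ be the least integer such that $e \ge \rho + 1$ and $e^2 \ge N + 1 + m$.
We assume the following.

\begin{Cond} \label{cd:N}
\begin{enumerate}
\item $N \ge r (r+3)$.
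\item $N + 1 > \kappa + r p (\rho + 2) + p (b+1) e$.
\end{enumerate}
\end{Cond}

Since $e = O (\sqrt{N})$, this holds for all $n$ beyond a bound depending only on $p$, $r$, $m$ and $b$.
Note that (1) implies $n \ge 3$.
We identify $\mbP^{r-1}$ with $\Lambda$, so that $Z \subset \Lambda \subset \mbP^N$.

We first cut $Y$ by $r$ equations in order to avoid $\pi (\Sigma)$.
For $G_1,\dots,G_r \in W$ we set $V = (G_1 = \cdots = G_r = 0) \subset Y$ and consider the following condition.

\begin{Cond} \label{cd:G}
\begin{enumerate}
\item $G_1,\dots,G_r$ have no common zero on $\Sigma$.
\item Their differentials, taken on $\mbP^N$, are linearly independent at each geometric point of $\Lambda$.
\item $V$ is smooth of pure dimension $N - r$.
\end{enumerate}
\end{Cond}

\begin{Lem} \label{lem:G}
A general $(G_1,\dots,G_r) \in W^r$ satisfies \emph{Condition \ref{cd:G}}.
\end{Lem}

\begin{proof}
The set $\Sigma$ has dimension $r-1$ and contains no base point of $W$, which gives (1).
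By Lemma \ref{lem:Lambda}.(3), the tuples with dependent differentials at a given point of $\Lambda$ have codimension at least $r + 1 > \dim \Lambda$.
This gives (2), and (2) implies that $V$ is smooth of codimension $r$ along $\pi (\Lambda)$.
Outside $\pi (\Lambda)$ we apply Lemmas \ref{lem:Lambda}.(2) and \ref{lem:Bertini}.
\end{proof}

As $K$ is infinite, we may fix such a tuple defined over $K$.
Let $c$ be given by Lemma \ref{lem:height} and let
\[
\Xi = \{\, x \in \mbP^N (K') \mid x \notin \Lambda, \ h (x) \le c \,\}.
\]
This is a finite set.

We now define the last equation.
Let $\nu$ be a form of degree $e$ in $e$ variables, with $v$-integral coefficients in $K$, whose reduction is the norm form of the degree $e$ extension of the residue field of $v$.
Dividing $e^2$ variables $y$ into $e$ blocks $y^{(0)},\dots,y^{(e-1)}$, we set $\Phi (y) = \sum_{i=0}^{e-1} t^i \nu (y^{(i)})$.
For $y \in K_v^{e^2}$ the non-zero summands have distinct valuations modulo $e$.
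Hence
\begin{equation} \label{eq:Phi}
v (\Phi (y)) \le e \min_i v (y_i) + e - 1.
\end{equation}

Let $Q_1,\dots,Q_s$ be the forms $g_i (\lambda_{0,1},\dots,\lambda_{0,r})$ together with the $b$th powers of $N + 1 - r$ linear forms defining $\Lambda$.
They have degree $b$, they vanish on the scheme $Z$, and their common zero set is the support of $Z$.
We have $s \le e^2$.
Put $a = (b+1) e$ and
\[
A = \sum_{k=1}^r \lambda_{k,k} \lambda_{0,k}^{a-1}, \qquad
B = \Phi (Q_1,\dots,Q_s,0,\dots,0) \, \Phi (x_0,\dots,x_N,0,\dots,0).
\]
Both are forms of degree $a$, and $A$ vanishes on $\Lambda$.
For $H_1,\dots,H_s \in R_{pe}$ we set
\[
F = A^p + t B^p + \sum_{i=1}^s Q_i^{pe} H_i \in R_{pa}
\]
and
\[
\begin{split}
X &= (G_1 = \cdots = G_r = F = 0) \subset Y^{\circ}, \\
X' &= (G_1 = \cdots = G_r = F = 0) \subset \mbP^N.
\end{split}
\]
Then $X$ is projective and $X' = \pi^{-1} (X)$ contains $Z$.
By Lemma \ref{lem:Lambda}.(1), $\pi$ embeds $Z$ in $X$.

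\begin{Cond} \label{cd:H}
\begin{enumerate}
\item Every coefficient of every $H_i$ has valuation at least $2 p e$ at $v$.
\item $F$ does not vanish at any point of $\Xi$.
\item $X$ is smooth of pure dimension $n$.
\end{enumerate}
\end{Cond}

\begin{Lem} \label{lem:smZ}
For any $H_1,\dots,H_s \in R_{pe}$, the scheme $X$ is smooth of dimension $n$ along $\pi (Z)$.
\end{Lem}

\begin{proof}
We work over $\Kb$.
Let $z = \sum z_l \varepsilon_l$ represent a point of $Z$, and let $\mfm \subset R \otimes \Kb$ be the maximal ideal of $\pi (z)$.
We have $Q_i^p \in \mfm$ and $e \ge 2$, so $F \equiv A^p \pmod{\mfm^2}$.

We claim that $A^p \notin \mfm^2$.
Choose $k$ with $z_k \ne 0$, and consider the line $\gamma (\tau) = z + \tau z^{[k]}$.
We have $\gamma (\tau)^{[k]} \equiv z^{[k]} \pmod{\tau^p}$.
So for $f \in \mfm$,
\[
\frac{d}{d \tau} f (\gamma (\tau)) \equiv (D_k f) (\gamma (\tau)) = 0 \pmod{\tau^p},
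\]
and $f (\gamma (\tau))$ is divisible by $\tau^p$.
Every element of $\mfm^2$ therefore restricts to a multiple of $\tau^{2p}$.
On the other hand, \eqref{eq:lambda} gives $A (\gamma (\tau)) = \tau z_k^{p^k + a - 1}$, so that $A^p$ vanishes to order exactly $p$.
This proves the claim.

Thus $d F$ is a non-zero cotangent vector of $\hat{Y}^{\circ}$ at $\pi (z)$, and it is killed by $\pi^*$.
The pullbacks of $d G_1,\dots,d G_r$ are linearly independent by Condition \ref{cd:G}.(2).
Hence $d G_1,\dots,d G_r, d F$ are linearly independent.
\end{proof}

\begin{Lem} \label{lem:H}
There are $H_1,\dots,H_s \in R_{pe}$ satisfying \emph{Condition \ref{cd:H}}.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:jets}, the space $\sum_i Q_i^{pe} R_{pe}$ generates $1$-jets on $V \setminus \pi (Z)$.
So (3) holds for general $H_i$ by Lemmas \ref{lem:Bertini} and \ref{lem:smZ}.
The same space contains all the $Q_i^{pe} x_k^{pe}$, and so has no base point in the finite set $\Xi$.
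Hence (2) holds for general $H_i$.
Finally, the tuples satisfying (1) are Zariski dense in the affine space $R_{pe}^s$.
\end{proof}

We fix such $H_1,\dots,H_s$.

\begin{Lem} \label{lem:local}
$X' (K_v) = Z (K_v)$.
\end{Lem}

\begin{proof}
Let $x \in K_v^{N+1}$, with $\min_i v (x_i) = 0$, represent a point outside $Z$.
Then $\delta = \min_i v (Q_i (x))$ is finite, and $v (B (x)) \le e \delta + 2 e - 2$ by \eqref{eq:Phi}.
The valuations of $A (x)^p$ and $t B (x)^p$ cannot be equal, so
\[
v (A (x)^p + t B (x)^p) \le 1 + p (e \delta + 2 e - 2) < p e \delta + 2 p e.
\]
By Condition \ref{cd:H}.(1), the remaining terms of $F (x)$ have valuation at least $p e \delta + 2 p e$.
Hence $F (x) \ne 0$.
\end{proof}

\begin{Prop} \label{prop:X}
$X$ is a smooth Fano variety of dimension $n$ which satisfies $(1)$, $(2)$ and $(3)$ of \emph{Theorem \ref{mainthm3}}.
\end{Prop}

\begin{proof}
The map $X' \to X$ is a finite flat universal homeomorphism.
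In particular $X'$ is a complete intersection of dimension $n \ge 3$.
By Theorem \ref{thm:Lef}, $X_{\Kb}$ is connected and simply connected.
Being smooth, it is integral.
Taking norms shows that the kernel of $\operatorname{Pic} (X_{\Kb}) \to \operatorname{Pic} (X'_{\Kb}) = \mbZ$ is torsion, so the Picard number is one.
By Lemma \ref{lem:charts}.(3) and adjunction,
\[
\pi^* \omega_X \cong \mcO_{X'} \big( \kappa + r p (\rho + 2) + p (b+1) e - N - 1 \big).
\]
Thus $\omega_X^{-1}$ is ample by Condition \ref{cd:N}.(2).
The embedding $Z \to X$ factors through $X'$, so property (2) follows from Lemma \ref{lem:Brconst}.

It remains to prove $X (K) = Z (K)$.
Let $y \in X (K)$ and let $x$ be the point of $X'$ above it.
Suppose that $x$ is not $K$-rational.
Then $x \notin \Lambda$, because $\pi|_{\Lambda}$ is a closed immersion.
Lemma \ref{lem:height} shows that $x \in \Xi$, and this contradicts Condition \ref{cd:H}.(2).
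Hence $x \in X' (K)$, and Lemma \ref{lem:local} gives $x \in Z (K)$.
\end{proof}

\begin{proof}[Proof of \emph{Theorem \ref{mainthm3}}]
In view of Proposition \ref{prop:X}, we only have to show that the construction is effective.
The field $K$ is computable.
We find $N$ by testing Condition \ref{cd:N}, and $\nu$ by a search in a finite field.
As a module over $K [x_0^p,\dots,x_N^p]$, the ring $R$ is the kernel of the explicit map $(D_1,\dots,D_r) \colon S \to S^r$ of finite free modules.
So Gr\"obner bases give generators and relations for $R$.
Condition \ref{cd:G} is then decidable by the Nullstellensatz and the Jacobian criterion.
We enumerate $W^r$ until it holds, and the search stops by Lemma \ref{lem:G}.
Next we compute $c$ and list $\Xi$.
Condition \ref{cd:H} is now decidable as well, and an enumeration of $R_{pe}^s$ stops by Lemma \ref{lem:H}.
A Veronese subring of $R/(G_1,\dots,G_r,F)$ then gives equations of $X$ in a projective space.
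\end{proof}

\section{Proof of Theorem \ref{mainthm2}} \label{sec:pf2}

We start from a well known type of finite counterexample to the Hasse principle.

\begin{Lem} \label{lem:Z0}
There is a subscheme $Z_0 \subset \mbP^1_K$, defined by one form of degree $9$, which has a $0$-cycle of degree one and a point over every completion of $K$, but no $K$-point.
\end{Lem}

\begin{proof}
Let $K_1$ and $K_4$ be the constant field extensions of $K$ of degree $2$ and $3$.
The places of even degree are those which split in $K_1$.
Choose two of them, $w_1$ and $w_2$.
There is a separable quadratic extension $K_2 \ne K_1$ of $K$ which is unramified outside $\{w_1,w_2\}$.
Indeed, if $p$ is odd, we adjoin a square root of a generator of the group of $\{w_1,w_2\}$-units modulo constants.
If $p = 2$, we adjoin a root of $y^2 + y = f$, where $f$ has a pole of odd order at $w_1$ and no other pole.
Let $K_3$ be the third quadratic subextension of $K_1 K_2/K$.

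A place of odd degree is unramified in $K_1 K_2$.
Its decomposition group is therefore cyclic, and it splits in one of $K_1, K_2, K_3$.
So $Z_0 = \Spec (K_1 \times K_2 \times K_3 \times K_4)$ has a point over every completion.
It has no $K$-point, it has closed points of degree $2$ and $3$, and it embeds in $\mbP^1_K$ because $K$ is infinite.
\end{proof}

\begin{Lem} \label{lem:BM}
Let $Z \subset X$ be as in \emph{Theorem \ref{mainthm3}}.
Then
\[
Z (\bfA_K) \subset X (\bfA_K)^{\Br} = X (\bfA_K)^{\textup{\'et},\Br}.
\]
\end{Lem}

\begin{proof}
Let $(z_w) \in Z (\bfA_K)$ and $\alpha \in \Br (X)$.
With $\alpha_0$ as in Theorem \ref{mainthm3}.(2), the reciprocity law gives
\[
\sum_w \operatorname{inv}_w \alpha (z_w) = \sum_w \operatorname{inv}_w \alpha_0 = 0.
\]
Since $X$ is geometrically simply connected, every torsor over $X$ under a finite \'etale $K$-group is pulled back from $\Spec K$.
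One of its twists then has a section over $X$, and the equality follows.
\end{proof}

Theorem \ref{mainthm2} follows by applying Theorem \ref{mainthm3} and Lemma \ref{lem:BM} to $Z = Z_0$.
Here $r = 2$, $m = 1$ and $b = 9$, so the bound on $n$ in Condition \ref{cd:N} depends only on $p$.

\section{Proof of Theorem \ref{mainthm1}} \label{sec:pf1}

We use Hilbert's tenth problem in the following form.

\begin{Thm}[{\cite{Phe}, \cite{Vid}, \cite{Shl}, \cite{Eis}}] \label{thm:H10}
For a global function field $K$, there is no algorithm which decides whether a finite system of polynomial equations with coefficients in $K$ has a solution in $K$.
\end{Thm}

We have to pass from affine equations to projective ones.
Over number fields this was done by Poonen \cite{PoEx} with Ch\^atelet surfaces.
We give a direct argument valid for every $p$, which borrows from \cite{PoInt} the use of traces of quaternions of norm one.

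Fix two places $v_1 \ne v_2$ of $K$ and elements $t_1, t_2 \in K$ with $v_i (t_j) = \delta_{ij}$.
Let $O \subset K$ be the ring of elements which are integral at $v_1$ and $v_2$.

\begin{Lem} \label{lem:quadric}
There are a quadric $T \subset \mbP^4_K$ and linear forms $\ell$ and $\xi_0$ such that $\xi_0$ vanishes at no point of $T (K)$, and such that $\psi = \ell/\xi_0$ satisfies
\[
O \subset \psi (T (K)) \subset (t_1 t_2)^{-1} O.
\]
\end{Lem}

\begin{proof}
Let $D$ be the quaternion division algebra over $K$ ramified exactly at $v_1$ and $v_2$.
Let $T \subset \mbP (D \oplus K)$ be defined by $\Nrd (\xi) = \xi_0^2$.
It has no $K$-point with $\xi_0 = 0$.
A quadratic extension of a finite field contains an element of norm one which is not in the base field.
So there is $u_0 \in O$ such that $y^2 - u_0 y + 1$ is irreducible modulo $v_1$ and modulo $v_2$.
We set $\ell = (\Trd (\xi) - u_0 \xi_0)/(t_1 t_2)$.

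An element of reduced norm one in a division algebra over a local field has integral reduced trace.
This gives the second inclusion.
For the first, let $f \in O$ and $u = u_0 + t_1 t_2 f$.
The separable polynomial $y^2 - u y + 1$ is irreducible over $K_{v_1}$ and $K_{v_2}$.
The quadratic field which it defines therefore splits $D$, and so embeds in $D$.
A root $\xi \in D$ satisfies $\Nrd (\xi) = 1$ and $\psi (\xi : 1) = f$.
\end{proof}

\begin{Lem} \label{lem:proj}
Given a finite system of polynomial equations over $K$, one can compute a projective $K$-scheme $Z_1$ which has a $K$-point if and only if the system has a solution in $K$.
\end{Lem}

\begin{proof}
Let $f_1,\dots,f_l \in K [a_0,\dots,a_m]$ be the homogenizations of the given polynomials with respect to a new variable $a_0$.
Consider the following equations in the variables $a_0,\dots,a_m,y,z$:
\begin{equation} \label{eq:sys}
f_1 = \cdots = f_l = 0, \qquad (t_1^2 y - 1)(t_2^2 y - 1) = a_0 z.
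\end{equation}
In a solution with values in $(t_1 t_2)^{-1} O$ we have $v_i (t_i^2 y) > 0$.
Hence $a_0 \ne 0$, and the given system is solvable in $K$.

Conversely, a solution of the given system yields a common zero of the $f_i$ with all $a_k \in O$ and $a_0 \ne 0$.
Choose $y \in O$ very close to $t_1^{-2}$ at $v_2$ and very close to $t_2^{-2}$ at $v_1$.
Then the element $z$ determined by \eqref{eq:sys} lies in $O$.

By Lemma \ref{lem:quadric}, the given system is thus solvable in $K$ if and only if \eqref{eq:sys} is solvable in $\psi (T (K))$.
Replace the $m+3$ variables by the functions $\psi$ on the factors of $T^{m+3}$ and clear denominators.
The denominators vanish at no $K$-point, so the resulting closed subscheme $Z_1 \subset T^{m+3}$ has the required property.
\end{proof}

\begin{proof}[Proof of \emph{Theorem \ref{mainthm1}}]
Given a system of polynomial equations, we compute $Z_1$ as in Lemma \ref{lem:proj} and apply Theorem \ref{mainthm3} to the disjoint union $Z = Z_0 \sqcup Z_1$, where $Z_0$ is as in Lemma \ref{lem:Z0}.
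We obtain equations of a geometrically simply connected smooth Fano variety $X$ of geometric Picard number one with $X (K) = Z_1 (K)$.
Lemma \ref{lem:BM} gives $X (\bfA_K)^{\Br} \ne \emptyset$.
An algorithm as in the statement would therefore contradict Theorem \ref{thm:H10}.
\end{proof}

\section{A supplemental result} \label{sec:supple}

We justify the limitation mentioned in Section \ref{sec:intro}.
The differential forms below are the geometric counterparts of the $\eta_j$ in the proof of Lemma \ref{lem:height}.

\begin{Prop} \label{prop:forms}
The variety $X$ constructed in \emph{Section \ref{sec:pf3}} satisfies $H^0 (X, \Omega_X^1) \ne 0$.
In particular it is not separably rationally connected.
\end{Prop}

\begin{proof}
We view $u = x^{[1]}$ as a vector of regular functions on $\hat{Y}^{\circ}$.
The function $\Delta_I (u) = \Delta_I (x)^p$ is a $p$th power in $R$, so its differential is zero.
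It follows that $d u = \sum_{j=1}^r \theta_j u^{[j]}$ for unique regular $1$-forms $\theta_j$ on $\hat{Y}^{\circ}$.
In a local trivialization of $\hat{Y}^{\circ} \to Y^{\circ}$ with fiber coordinate $\tau$, we have $u = \tau^p \tilde{u}$ and $d u = \tau^p d \tilde{u}$, where $\tilde{u}$ comes from $Y^{\circ}$.
Hence the forms $u_i^{p^j - 1} \theta_j$ descend to regular forms on $Y^{\circ}$.
It is enough to show that some $d u_i$ is non-zero on the cone over $X$.

Since $\dim \Lambda \ge 1$, the form $F$ vanishes at some geometric point $z$ of $\Lambda$, and $z$ lies on $X'$.
By Lemma \ref{lem:charts}.(1), the $d u_i$ span the $r$-dimensional kernel of $\pi^*$ at $\pi (z)$.
By Condition \ref{cd:G}.(2), this kernel meets the span of $d G_1,\dots,d G_r, d F$ in dimension at most one.
As $r \ge 2$, the first assertion follows.
The second follows from it by \cite[Corollary IV.3.8]{KolBook}.
\end{proof}

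\end{document}
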